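\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{SDP}[theorem]{SDP}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SR}{\mathsf{SR}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Semi-random Graphs with Arbitrary Communities:\\ An Approximation Scheme for Minimum Bisection\\ and Exact Recovery at the Sharp Threshold}
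\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum Bisection is NP-hard to approximate within any constant factor. We study it in the semi-random model of Makarychev, Makarychev and Vijayaraghavan. Each pair across a planted bisection becomes an edge with probability $p$. An adversary then deletes any crossing edges and chooses the graphs on the two sides at will. The best previous guarantee in this model, from 2012, loses a constant factor both in the cost and in the balance.

We give an approximation scheme. For every $\e>0$, if $pn\ge C(\e)\log n$, we find in polynomial time a bisection with exactly equal sides that cuts at most $\e pn^2$ more edges than the planted one. The same holds for any fixed number of parts of prescribed sizes.

We also recover the planted bisection exactly when every cut inside either side has edge density at least $(1+\gamma)p$, for any fixed $\gamma>0$ and $pn\ge C(\gamma)\log n$. No spectral assumption is made. With $1-\gamma$ in place of $1+\gamma$, recovery is impossible.
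\end{abstract}

\section{Introduction}

For a graph $G=(V,E)$ on $n$ vertices and a partition $\cZ$ of $V$, let $\cut(\cZ)$ be the number of edges whose ends lie in different parts. Minimum Bisection asks for the cheapest partition into two parts of $n/2$ vertices each. R\"acke \cite{R08} gave an $O(\log n)$-approximation algorithm. Arora, Rao and Vazirani \cite{ARV09} obtained the ratio $O(\sqrt{\log n})$ when the two parts need only have $\Omega(n)$ vertices. Bonnet \cite{B26}, building on \cite{O26}, recently showed that every constant ratio for Minimum Bisection is NP-hard.

Random instances are much easier. In the stochastic block model, the planted bisection can be found exactly. The algorithms for that model rely on the communities themselves being random graphs, or containing random graphs, which is a strong assumption about a real network. Makarychev, Makarychev and Vijayaraghavan \cite{MMV12} proposed a model in which only the edges \emph{between} the communities are random. They gave a constant factor bi-criteria approximation algorithm. They also recovered most of the planted bisection when the expansion of the communities exceeds the noise by a large constant factor.

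This leaves open whether those constant factors are the price of worst-case communities. We show that they are not, once the random edges have logarithmic average degree. The losses in cost and in the required expansion can be made arbitrarily small, and the loss in balance can be removed.

\paragraph{Organization.}
Sections \ref{sec:model} and \ref{sec:results} contain the model and the results. The relaxation is in Section \ref{sec:sdp}, and an outline of the proofs is in Section \ref{sec:overview}. Sections \ref{sec:scheme}, \ref{sec:exact} and \ref{sec:balanced} prove the three theorems.

\subsection{The Semi-random Model}\label{sec:model}

\begin{definition}[\cite{MMV12}]
An instance of $\SR(n,k,p)$ is produced in three steps.
\begin{enumerate}
\item The adversary chooses a partition $\cS=(S_1,\dots,S_k)$ of $V=[n]$.
\item Each pair of vertices in different parts is placed in a set $R$ independently with probability $p$.
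\item After seeing $R$, the adversary chooses any graph $G$ on $V$ whose edges between different parts all belong to $R$.
\end{enumerate}
When $\cS=(S,S')$ is a bisection, we write $\SR(n,p)$.
\end{definition}

The planted partition cannot always be identified, since the adversary can make $G$ empty. For bisections, \cite{MMV12} therefore measure the approximation ratio against $\E|R|=pn^2/4$.

\subsection{Our Results}\label{sec:results}

Our main result is an approximation scheme that respects the part sizes exactly.

\begin{theorem}\label{thm:main}
For every $\e>0$ and $k\ge2$ there are a constant $C$ and a randomized algorithm with running time $f(\e,k)\,n^{O(k)}$ with the following guarantee. Given a graph from $\SR(n,k,p)$, the value $p$ and the sizes $|S_1|,\dots,|S_k|$, it outputs with high probability a partition $\cZ$ with exactly these sizes such that
\[ \cut(\cZ)\le \cut(\cS)+\e pn^2+Cn\log n . \]
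\end{theorem}

In particular, when $pn\ge C(\e)\log n$ we find a true bisection of cost at most $(1+\e)pn^2/4$. The function $f$ is doubly exponential in $\poly(k/\e)$, and we have not tried to optimize it. We prove a more general deterministic statement, Theorem \ref{thm:general}.

Next we consider recovery. Write $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$. The \emph{sparsity} of the graph induced on a set $P$ is
\[ \sigma(P)=\min_{\emptyset\ne X\subsetneq P}\frac{e(X,P\setminus X)}{|X|\,|P\setminus X|}. \]

\begin{theorem}\label{thm:exact}
For every $\gamma\in(0,1]$ there is a constant $C$ such that the following hold in $\SR(n,p)$ when $pn\ge C\log n$.
\begin{enumerate}
\item[(a)] If $\sigma(S),\sigma(S')\ge(1+\gamma)p$, a randomized polynomial time algorithm, given $G$ and $p$, outputs $\{S,S'\}$ with high probability.
\item[(b)] There is an adversary for which $\sigma(S),\sigma(S')\ge(1-\gamma)p$ with high probability, while $S$ is uniformly random and independent of $G$.
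\end{enumerate}
\end{theorem}

The algorithm in (a) never verifies its hypothesis. Indeed, the sparsity of a weighted graph is NP-hard to approximate within any constant factor \cite{O26}.

Our method also improves the bi-criteria result of \cite{MMV12}, which requires $pn=\Omega(\sqrt{\log n}\,(\log\log n)^2)$. The next theorem shows that $pn\ge\sqrt{\log n}$ is enough.

\begin{theorem}\label{thm:balanced}
There is a randomized polynomial time algorithm that, given $p$ and a graph from $\SR(n,p)$, outputs with high probability a cut with $\Omega(n)$ vertices on each side and $O(pn^2+n\sqrt{\log n})$ edges.
\end{theorem}

The smallest density at which a constant factor is possible was asked for in \cite{CDM24}, and we do not determine it. We do show, in Appendix \ref{app:hard}, that an additive error is needed in Theorem \ref{thm:main} at every density $p\ge1/n$: no polynomial time algorithm finds a bisection of cost $O(\cut(\cS))$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

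\subsection{Related Work}

\paragraph{Stochastic block models.}
Boppana \cite{B87} recovered the planted bisection when the two sides are random graphs of density sufficiently above $p$. Feige and Kilian \cite{FK01} allowed an adversary to add edges inside the sides and delete edges across. The exact threshold of the random model was found in \cite{ABH16,MNS15}. For communities that contain random graphs, these results allow smaller gaps than Theorem \ref{thm:exact}, but they do not cover general communities. Bhaskara et al.\ \cite{BJK24} showed that spectral bisection recovers adversarial communities exactly if the internal degrees and a spectral gap are $\Omega(\sqrt n+pn)$ and no crossing edge is deleted.

\paragraph{Semi-random models with arbitrary communities.}
The closest work is \cite{MMV12}. Besides the approximation algorithm above, it recovers all but a small constant fraction of the vertices when the sides have sparsity at least a large constant times $p$. Our Lemma \ref{lem:short} is a relative of its geometric expansion property, and we borrow its distinction between heavy and light vertices. Constant factor bi-criteria algorithms were later given for permutation-invariant crossing edges \cite{MMV14}, and in almost linear time \cite{CDM24}. Guarantees of the form $(1+\e)\mathrm{OPT}+n\poly\log n$ are known for feedback arc set and correlation clustering when a random subset of the edges of a given graph is corrupted \cite{MMV13,MMV15}. Those problems have no balance constraint.

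\paragraph{Approximation schemes for pseudo-random graphs.}
Additive approximation schemes for cut problems are known for dense graphs \cite{AKK99,FK99} and for sparse graphs without dense spots \cite{CCF10}. The hypothesis there concerns the whole graph, and the error is proportional to its number of edges. Our hypothesis concerns only the unknown crossing edges, which may be a vanishing fraction of the graph.

\paragraph{Expansion combined with routing.}
A similar combination appears in the work of Louis and Venkat \cite{LV18} on planted vertex cuts. Their dual certificate has two ingredients, neither of which suffices alone. An expander is exchanged for a weighted complete graph, and the remaining terms are obtained by routing flow along short paths, with a budget at each vertex. Our decomposition has a similar division of labour, but bounds the cut function from above. Here the pseudo-random part is hidden, so the algorithm has to find it. Vertex budgets reappear in our recovery algorithm.

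\subsection{SDP Relaxation}\label{sec:sdp}

There is a variable $x_{uv}$ for each unordered pair of vertices, and $x_{uu}=0$. Let $\cK$ be the convex set defined by
\[ 0\le x_{uv}\le1,\qquad x_{uw}\le x_{uv}+x_{vw},\qquad (1-x_{uv})_{u,v\in V}\succeq0 . \]
For $x\in\cK$ there are vectors $f_u$ with $\|f_u\|^2=1/2$ and $\|f_u-f_v\|^2=x_{uv}$. The indicator vector $x^{\cZ}$ of the pairs separated by a partition $\cZ$ lies in $\cK$.

For a set $F$ of pairs, put $x(F)=\sum_{uv\in F}x_{uv}$. Let $K(U)$ be the set of all pairs inside $U$, and let $E(U)=E\cap K(U)$. Let $E(X,Y)$ be the set of edges with one end in $X$ and the other in $Y$, where $X$ and $Y$ may overlap. The relaxation has parameters $p\in(0,1]$ and $\lambda\ge1$.

\begin{SDP}\label{sdp}
Find $x\in\cK$ such that, for all non-empty $U,X,Y\subseteq V$ and all integers $j\ge1$,
\begin{align}
x(E(U))&\le\lambda j|U|+30p\Big(1+2^{-j}\sqrt{n/|U|}\Big)\,x(K(U)),\label{eq:c1}\\
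x(E(X,Y))&\le\lambda n+30p|X||Y|.\label{eq:c2}
\end{align}
\end{SDP}

These constraints say that the cut edges have no dense spots. We call a partition $\cS$ \emph{$(p,\lambda)$-diffuse} if $x^{\cS}$ satisfies them. This property is preserved when $p$ or $\lambda$ increases. The next lemma is a union bound, proved in Appendix \ref{app:diffuse}.

\begin{lemma}\label{lem:diffuse}
With probability at least $1-2n^{-13}$ over $R$, the planted partition is $(p,30)$-diffuse in every graph that the adversary can choose.
\end{lemma}

Theorem \ref{thm:main} therefore follows from the next statement, which applies to all graphs.

\begin{theorem}\label{thm:general}
For every $\e>0$ and $k\ge2$ there are a constant $C$ and a randomized algorithm with running time $f(\e,k)\,n^{O(k)}$ with the following guarantee. Suppose that $G$ has a $(p,\lambda)$-diffuse partition $\cS$ into $k$ parts. Given $G$, $p$, $\lambda$ and the part sizes, the algorithm outputs with high probability a partition $\cZ$ with these sizes such that
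\[ \cut(\cZ)\le\cut(\cS)+\e pn^2+C\lambda n\log n. \]
\end{theorem}

For example, suppose that the edges cut by $\cS$ lie in some unknown $d$-regular graph on $V$ whose non-trivial adjacency eigenvalues have absolute value at most $\lambda$. By the expander mixing lemma, $\cS$ is $(d/n,\lambda)$-diffuse.

\subsection{Proof Overview}\label{sec:overview}

\subsubsection{Theorems \ref{thm:main} and \ref{thm:balanced}}

We replace $G$ by an object that can be optimized by dynamic programming. A few edges are discarded. Some of the others are replaced by a weighted complete graph whose weights are constant on a bounded number of blocks. The rest are routed along the paths of a forest. This nearly upper bounds the cost of every partition. The bound is nearly tight for $\cS$ provided that little of the routed flow crosses $\cS$ (Lemma \ref{lem:sufficient}).

We build such an object from a metric $x\in\cK$. We cut $V$ into clusters of diameter $\eta$, and route inside each cluster on a random tree. The route of an edge $e$ has expected length $O(\min\{\eta,x_e\log n\})$. The main estimate, Lemma \ref{lem:short}, deduces from \eqref{eq:c1} that
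\[ \sum_{e\in E}\min\{1,x_e/\tau\}=O(pn^2+\lambda n/\tau)\qquad\text{for every }\tau\in(0,1]. \]
So the logarithmic stretch multiplies only the lower order term, and the routes have total length $O(\eta pn^2+\lambda n\log n)$. Few of the edges between clusters are short. The long ones have no dense spots by \eqref{eq:c2}, so a regularity lemma replaces them by a weighted complete graph.

The routes are short for $x$, but we need them to be short for $x^{\cS}$. If they are not, their load vector separates $x^{\cS}$ from $x$, and we move $x$ in that direction. This can happen only polynomially many times. We never solve SDP \ref{sdp} in full, and test only the constraints that the construction uses, as in the round-or-cut method \cite{CFLP00}. Theorem \ref{thm:balanced} uses the same estimate with $\tau=\Theta(1/\sqrt{\log n})$.

\subsubsection{Theorem \ref{thm:exact}}

Under the sparsity hypothesis, the bisection from Theorem \ref{thm:main} misplaces few vertices. We project it onto a polytope in which each vertex has a budget of slightly more than $pn/2$ fractional cut edges. The boundary of a small set inside a side exceeds its budget. This forces the errors to have a power-law tail, and rounding at least halves their number.

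\subsection{Notation}

Logarithms are natural unless a base is shown, and $t_+=\max\{t,0\}$. ``With high probability'' means with probability $1-1/\poly(n)$. The constants in $O(\cdot)$ are absolute. We put $\Ball(u,r)=\{v:x_{uv}\le r\}$. A constraint \eqref{eq:c1} or \eqref{eq:c2} is \emph{violated} if its left side exceeds its right side by more than $1$. We treat Gaussian sampling and square roots as exact; polynomially many bits of precision suffice.

For a $V\times V$ matrix $A$, let $A(X,Y)=\sum_{u\in X,v\in Y}A_{uv}$ and $\|A\|_\square=\max_{X,Y}|A(X,Y)|$. For a partition $\cP$ of $V$, the matrix $A_{\cP}$ is obtained by averaging $A$ over each block $P\times Q$ with $P,Q\in\cP$.

\section{An Approximation Scheme for Diffuse Partitions}\label{sec:scheme}

Fix $\eta\in(0,1/4]$. Until the proof of Theorem \ref{thm:general}, we assume that
\begin{equation}\label{eq:dense}
pn\ge C_1(\eta)\,\lambda\log n
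\end{equation}
for a sufficiently large $C_1(\eta)$. Since $p\le1$, this makes $n$ large. The absolute constant $c_0$ and the number $r(\eta)$ are fixed in Lemmas \ref{lem:route} and \ref{lem:regular}.

\subsection{A sufficient condition}

\begin{definition}
A \emph{decomposition} of $G$ consists of a splitting $E=E_0\sqcup E_1\sqcup E_2$, a rooted forest $T$ on $V$ of depth $O(\log n)$, and a partition $\cP$ of $V$ into at most $r(\eta)$ parts, such that:
\begin{enumerate}
\item[(a)] $|E_0|\le c_0\eta pn^2$;
\item[(b)] the two ends of each edge of $E_1$ lie in the same tree of $T$;
\item[(c)] the adjacency matrix $A$ of $E_2$ satisfies $\|A-A_{\cP}\|_\square\le\eta pn^2$.
\end{enumerate}
The edges of $T$ may be arbitrary pairs. Route each edge of $E_1$ along its path in $T$. The \emph{load} $\omega_{uv}$ is the number of these paths that use the pair $uv$.
\end{definition}

The next lemma shows that it suffices to find a decomposition for which $\ip{\omega,x^{\cS}}$ is small.

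\begin{lemma}\label{lem:sufficient}
Given a decomposition and $k$ part sizes, one can compute in time $f(\eta,k)\,n^{O(k)}$ a partition $\cZ$ with these sizes such that every partition $\cS$ with these sizes satisfies
\[ \cut(\cZ)\le(1+\eta)\big(\cut(\cS)+\ip{\omega,x^{\cS}}\big)+(c_0+3k^2)\eta pn^2 . \]
\end{lemma}

\begin{proof}
For $\cZ=(Z_1,\dots,Z_k)$ define
\[ \Phi(\cZ)=\ip{\omega,x^{\cZ}}+\sum_{a<b}A_{\cP}(Z_a,Z_b). \]
If $\cZ$ cuts an edge of $E_1$, it cuts a pair on the route of that edge. By (c), the second term is within $k^2\eta pn^2$ of the number of edges of $E_2$ cut by $\cZ$. Hence
\[ \cut(\cZ)\le\Phi(\cZ)+(c_0+k^2)\eta pn^2,\qquad
\Phi(\cS)\le\cut(\cS)+\ip{\omega,x^{\cS}}+k^2\eta pn^2 . \]
It remains to minimize $\Phi$ within a factor $1+\eta$, subject to the sizes.

Join a dummy root to the roots of $T$ by pairs of load zero. For a vertex $v$ and a set $J$ of its children, the \emph{piece} $(v,J)$ consists of $v$, the subtrees rooted in $J$, and the pairs joining them to $v$. Consider a labelling of a piece by $[k]$. Its \emph{cost} is the total load of the pairs it separates. Its \emph{counts} are the numbers $n_{a,P}$ of vertices other than $v$ that have label $a$ and lie in $P\in\cP$. Its \emph{sizes} are the $k$ sums $\sum_Pn_{a,P}$.

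We build $(v,\{w\})$ from the piece consisting of $w$ and all its children. We build $(v,J)$, for $|J|\ge2$, by merging the pieces for two halves of $J$. This recursion has height $H=O(\log^2n)$. Put $\xi=\eta/(4H)$. The \emph{signature} of a labelling records the label of $v$, the exact sizes, and each count rounded down to zero or a power of $1+\xi$. For each piece, we combine the labellings stored for its constituents in all consistent ways, and store the cheapest one of each signature.

By induction, for every labelling of a piece of height $t$, some stored labelling has the same label at $v$, the same sizes, no larger cost, and counts that are at most $(1+\xi)^t$ times as large. The second term of $\Phi$ is a quadratic form in the counts with non-negative coefficients, and $(1+\xi)^{2H}\le1+\eta$. So the best labelling of the right sizes stored at the dummy root is as required. The number of signatures is at most
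\[ k(n+1)^k\,O(\eta^{-1}\log^3n)^{k\,r(\eta)}\le f(\eta,k)\,n^{k+1}. \qedhere \]
\end{proof}

\subsection{Satisfying the sufficient condition}

Fix $x\in\cK$ with positive coordinates. We show how to find either a violated constraint or a decomposition for which $\ip{\omega,x}$ is small.

\paragraph{Counting short edges.}
The following lemma does not use \eqref{eq:dense}.

\begin{lemma}\label{lem:short}
Let $W\subseteq V$, let $0<\tau\le\beta\le1$, and let $\ell\ge1$ be an integer. If the inequality
\begin{equation}\label{eq:short}
\sum_{\substack{e\in E(W)\\ x_e\le\beta}}\min\Big\{1,\frac{x_e}{\tau}\Big\}
\le4000\bigg(\frac{\ell\lambda n}{\tau}+2^{-\ell}pn^2+p\sum_{uv\in K(W)}\min\Big\{1,\frac{\beta}{x_{uv}}\Big\}\bigg)
\end{equation}
fails, then a violated constraint can be found in time $\poly(n,\ell,\log(1/\tau))$ with probability at least $1-e^{-n}$.
\end{lemma}

\begin{proof}
For a scale $s>0$ we partition $W$ using the hash functions of \cite{DIIM04}. Take independent standard Gaussian vectors $g_1,\dots,g_4$ and independent uniform $\theta_1,\dots,\theta_4\in[0,1]$. Group the vertices $u\in W$ by the four integers $\lfloor\ip{g_m,f_u}/(2\sqrt s)+\theta_m\rfloor$.

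A given one of these integers agrees on $u$ and $v$ with probability $\E(1-a|N|)_+$, where $a=\frac12\sqrt{x_{uv}/s}$ and $N$ is a standard Gaussian. This is at least $1-a$. Bounding the Gaussian density by its maximum shows that it is at most $1/(a\sqrt{2\pi})\le\sqrt{s/x_{uv}}$. Thus $u$ and $v$ share a part with probability at least $1/16$ if $x_{uv}\le s$, and always with probability at most $\min\{1,s^2/x_{uv}^2\}$. With $U$ ranging over the parts, we get
\begin{equation}\label{eq:hash1}
\sum_{e\in E(W),\,x_e\le s}x_e\le16\,\E\sum_Ux(E(U)),\qquad
\E\sum_Ux(K(U))\le s\sum_{uv\in K(W)}\min\Big\{\frac{x_{uv}}s,\frac s{x_{uv}}\Big\}.
\end{equation}
Let $q(U)=\sum_{uv\in K(U)}x_{uv}^2$. Then $\E\sum_Uq(U)\le n^2s^2$ and $x(K(U))\le|U|\sqrt{q(U)}$. The Cauchy--Schwarz and Jensen inequalities give
\begin{equation}\label{eq:hash2}
\E\sum_U\sqrt{n/|U|}\;x(K(U))\le\sqrt n\;\E\sum_U\sqrt{|U|\,q(U)}\le n\,\E\Big(\sum_Uq(U)\Big)^{1/2}\le n^2s .
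\end{equation}

We use the scales $s_i=2^i\tau$ for $0\le i\le I$, where $I$ is least with $s_I\ge\beta$. Call a partition at scale $s_i$ \emph{bad} if one of its parts violates \eqref{eq:c1} with $j=\ell+i$. The algorithm draws $n^2$ partitions at each scale and tests all their parts. If some scale is bad with probability more than $1/n$, it succeeds with probability at least $1-e^{-n}$. So suppose that every scale is bad with probability at most $1/n$. We derive \eqref{eq:short}.

Bad partitions contribute at most $n$ to $\E\sum_Ux(E(U))$. For the others we sum \eqref{eq:c1} over the parts, and the unit slacks add at most $n$. By \eqref{eq:hash1} and \eqref{eq:hash2},
\begin{equation}\label{eq:scale}
\frac2{s_i}\sum_{e\in E(W),\,x_e\le s_i}x_e\le
\frac{96\lambda(\ell+i)n}{2^i\tau}+960\cdot2^{-\ell-i}pn^2+960p\sum_{uv\in K(W)}\min\Big\{\frac{x_{uv}}{s_i},\frac{s_i}{x_{uv}}\Big\}.
\end{equation}
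Now sum over $i$. An edge with $x_e\le\beta$ contributes at least $\min\{1,x_e/\tau\}$ on the left, at the first $i$ with $x_e\le s_i$. On the right, $\sum_i(\ell+i)2^{-i}\le4\ell$. The sum over $i$ of $\min\{x_{uv}/s_i,s_i/x_{uv}\}$ is at most $4$, and it is also at most $\sum_is_i/x_{uv}\le4\beta/x_{uv}$. This proves \eqref{eq:short}.
\end{proof}

\paragraph{Routing.}
We use the random partitions of \cite{CKR04}, arranged in a hierarchy as in \cite{FRT04}. The use of tree routings for bisection is due to R\"acke \cite{R08}. The following bound is immediate from \cite[Lemma 3.1]{MN07}.

\begin{fact}\label{fact:ckr}
Given a metric $x$ on $V$ and $\Delta>0$, one can sample in polynomial time a partition into parts of diameter at most $\Delta$ such that any $u,v$ with $x_{uv}\le\Delta/8$ are separated with probability at most
\[ \frac{16x_{uv}}{\Delta}\log\frac{|\Ball(u,\Delta)|}{|\Ball(u,\Delta/8)|}. \]
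\end{fact}

\begin{lemma}\label{lem:route}
There is an absolute constant $c_0$ for which a polynomial time algorithm returns one of the following with probability $1-O(2^{-n})$:
\begin{itemize}
\item a violated constraint; or
\item a splitting $E=E_0\sqcup E_1\sqcup E_2$ and a forest of depth $O(\log n)$ that satisfy (a) and (b), such that $\ip{\omega,x}\le c_0\eta pn^2$ and $x_e>\eta^3$ for all $e\in E_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\tau=\eta^3/\log n$ and $w_e=\min\{1,x_e/\tau\}$. Call $u$ \emph{light} if $|\Ball(u,\eta/8)|<\eta n$, and let $W$ be the set of light vertices. For light $u$,
\[ \sum_{v\ne u}\min\{1,\eta^3/x_{uv}\}\le\eta n+8\eta^2n\le3\eta n. \]
Apply Lemma \ref{lem:short} to $V$ with $\beta=\ell=1$, and to $W$ with $\beta=\eta^3$ and $\ell=\lceil\log_2(1/\eta)\rceil$. In both cases \eqref{eq:dense} gives $\ell\lambda n/\tau\le\eta pn^2$. If \eqref{eq:short} fails in either case, we look for a violated constraint and return it. Otherwise
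\begin{equation}\label{eq:w}
\sum_{e\in E}w_e=O(pn^2),\qquad\sum_{e\in E(W),\,x_e\le\eta^3}w_e=O(\eta pn^2).
\end{equation}

Let $h=\lceil2\log_2n\rceil$ and $\Delta_i=2^{-i}\eta$. For $0\le i<h$, sample $\Pi_i$ from Fact \ref{fact:ckr} with $\Delta=\Delta_i$. Let $\Pi_h$ be the partition into singletons. The edges inside parts of $\Pi_0$ form $E_1$. Of the other edges, those with $x_e\le\eta^3$ form $E_0$, and the rest form $E_2$.

For a vertex $u$, let $u_i$ be the smallest vertex in its part of the common refinement of $\Pi_0,\dots,\Pi_i$. Then $u_h=u$, and the distance from $u_i$ to $u_{i-1}$ is at most $\Delta_{i-1}$. If $u\ne u_0$, take the least $i$ with $u_i=u$, and make $u_{i-1}$ the parent of $u$. This defines a forest $T$ of depth at most $h$, whose trees span the parts of $\Pi_0$. Each $u_i$ either equals $u_{i-1}$ or is a child of it.

\emph{The size of $E_0$.} Let $x_e\le\eta^3$, so that $x_e\le\eta/8$. If $e$ has an end that is not light, we apply Fact \ref{fact:ckr} at that end. Then $\Pi_0$ cuts $e$ with probability at most
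\[ (16x_e/\eta)\log(1/\eta)\le16\eta\cdot x_e/\eta^3\le16\eta w_e. \]
If both ends are light, the probability is at most $\min\{1,16x_e\log n/\eta\}\le w_e$. By \eqref{eq:w}, $\E|E_0|=O(\eta pn^2)$.

\emph{The length of the routes.} For $e=uv\in E_1$, let $\len(e)$ be the $x$-length of its route. Put $\len(e)=0$ for other edges, so that $\ip{\omega,x}=\sum_e\len(e)$. Suppose that $\Pi_i$ is the first partition that separates $u$ and $v$, and that $i\ge1$. Then $u_{i-1}=v_{i-1}$, so
\[ \len(e)\le2\sum_{m\ge i-1}\Delta_m=8\Delta_i\le4\eta. \]
We use Fact \ref{fact:ckr} at the levels $i<h$ with $\Delta_i\ge8x_e$, and bound the probability by $1$ at the others:
\begin{align*}
\E\len(e)&\le128x_e\sum_{i=1}^{h-1}\log\frac{|\Ball(u,\Delta_i)|}{|\Ball(u,\Delta_{i+3})|}+\sum_{i:\,\Delta_i<8x_e}8\Delta_i+8\Delta_h\\
&\le384x_e\log n+128x_e+8\eta/n^2 .
\end{align*}
Since $x_e\log n=\eta^3x_e/\tau$ and $\len(e)\le4\eta$, we obtain $\E\len(e)\le32\eta w_e+8\eta/n^2$. By \eqref{eq:w}, $\E\ip{\omega,x}=O(\eta pn^2)$.

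Choose $c_0$ so that $\E\big[|E_0|+\ip{\omega,x}\big]\le c_0\eta pn^2/2$. By Markov's inequality, one of $n$ independent trials succeeds with probability at least $1-2^{-n}$.
\end{proof}

\paragraph{Replacing the long edges by a complete graph.}
The next lemma is a sparse weak regularity lemma in the style of \cite{FK99,CCF10}. We prove it because we need it to exhibit a violated constraint when it fails. We use the algorithm of Alon and Naor \cite{AN06}: for an absolute constant $\alpha>0$, given a matrix $M$, it finds in deterministic polynomial time sets $X,Y$ with $|M(X,Y)|\ge\alpha\|M\|_\square$.

\begin{lemma}\label{lem:regular}
There is a number $r(\eta)=\exp(\poly(1/\eta))$ with the following property. If $x_e>\eta^3$ for all $e\in E_2$, then one can find in polynomial time either a violated constraint or a partition $\cP$ into at most $r(\eta)$ parts that satisfies (c).
\end{lemma}

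\begin{proof}
Start with $\cP=\{V\}$ and repeat the following step. Test \eqref{eq:c2} on all pairs $P,Q\in\cP$, and stop if it is violated. Otherwise run the Alon--Naor algorithm on $A-A_{\cP}$. If the sets it returns have $|(A-A_{\cP})(X,Y)|\le\alpha\eta pn^2$, then (c) holds and we stop. If not, replace $\cP$ by its refinement $\cP'$ by $X$ and $Y$.

Put $L=60/\eta^3$. A partition that passes the test satisfies
\begin{equation}\label{eq:block}
A(P,Q)\le2\eta^{-3}x(E(P,Q))\le L(\lambda n+p|P||Q|)\qquad\text{for all }P,Q\in\cP.
\end{equation}
In particular $m=A(V,V)\le2Lpn^2$. We may assume $m>0$. With $0\log0=0$, define
\[ \Psi(\cP)=\sum_{u,v}(A_{\cP})_{uv}\log\frac{(A_{\cP})_{uv}}p . \]
Initially $\Psi=m\log(m/pn^2)\ge-pn^2$.

Since $A_{\cP}$ is obtained by averaging $A_{\cP'}$, the difference $\Psi(\cP')-\Psi(\cP)$ is $m$ times the relative entropy of $A_{\cP'}/m$ with respect to $A_{\cP}/m$. Also $A_{\cP'}(X,Y)=A(X,Y)$, so the entrywise $\ell_1$ distance between $A_{\cP'}$ and $A_{\cP}$ exceeds $\alpha\eta pn^2$. By Pinsker's inequality,
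\[ \Psi(\cP')-\Psi(\cP)\ge\frac{(\alpha\eta pn^2)^2}{2m}\ge\frac{\alpha^2\eta^2}{4L}\,pn^2 . \]
After $t=\lceil4L(2L\log(2L)+3)/(\alpha\eta)^2\rceil$ refinements we would therefore have $\Psi\ge(2L\log(2L)+2)pn^2$.

Suppose that this last partition, which has at most $4^t$ parts, passed the test. By \eqref{eq:block}, the blocks with $p|P||Q|\ge\lambda n$ have density at most $2Lp$. Together they contribute at most $m\log(2L)$ to $\Psi$. Every other block has $A(P,Q)\le2L\lambda n$ and density at most $1\le pn$, so it contributes at most $2L\lambda n\log n$. If $C_1(\eta)\ge2L\cdot16^t$, this gives $\Psi\le(2L\log(2L)+1)pn^2$, a contradiction. So the procedure stops after at most $t$ refinements, and we take $r(\eta)=4^t$.
\end{proof}

\paragraph{Moving towards the planted partition.}
The last ingredient is the classical relaxation method for linear inequalities \cite{MS54}. Let $\cK'=\{x\in\cK:x(K(V))\ge n^2/4\}$.

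\begin{lemma}\label{lem:search}
Let $n\ge4$, and let $\mathcal C$ be $\cK$ or $\cK'$. There is a polynomial time procedure that runs for $10^4n^8+1$ rounds. In each round it proposes a point $x\in\mathcal C$ with positive coordinates, and receives a vector $a$ with $\|a\|_2\le100n^3$. For every $x^*\in\mathcal C$, some round has $\ip{a,x^*-x}<1$.
\end{lemma}

\begin{proof}
Put $N=100n^3$, and start at the point whose coordinates all equal $3/4$. After receiving $a$, move to an interior point of $\mathcal C$ within distance $1/(6nN^2)$ of the Euclidean projection of $x+a/N^2$ onto $\mathcal C$. The ellipsoid method finds such a point in polynomial time, because $\mathcal C$ has a separation oracle and contains a ball of inverse polynomial radius around the starting point.

If $\ip{a,x^*-x}\ge1$, then $\|x+a/N^2-x^*\|^2\le\|x-x^*\|^2-1/N^2$. Projection does not increase the distance to $x^*$. Since $\mathcal C$ has diameter at most $n$, the error in the projection adds at most $1/(2N^2)$ to the squared distance. So each such round reduces the squared distance by at least $1/(2N^2)$. It starts below $n^2/2$, so not all of the $n^2N^2+1$ rounds are of this kind.
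\end{proof}

Write a violated constraint as $\ip{b,x}\le b_0$. Its coefficients have absolute value at most $60\sqrt n$. Hence $a=-b$ is a legal response, and $\ip{a,x^{\cS}-x}>1$ for every diffuse $\cS$. A load vector is also a legal response, since it has at most $n$ non-zero entries, each at most $n^2$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Assume $\e\le1$, and let $\eta$ be a small absolute constant times $\e/k^2$. If $C_1(\eta)\lambda\log n>n$, then every partition satisfies the claimed bound. Otherwise replace $p$ by $\max\{p,C_1(\eta)\lambda\log n/n\}$. Now \eqref{eq:dense} holds, $\cS$ is still diffuse, and it suffices to achieve the error $\e pn^2$ for the new $p$.

Run Lemma \ref{lem:search} on $\cK$. For each proposal $x$, apply Lemma \ref{lem:route} and then Lemma \ref{lem:regular}. If a violated constraint is found, respond with $-b$. Otherwise we have a decomposition with $\ip{\omega,x}\le c_0\eta pn^2$. Record the partition given by Lemma \ref{lem:sufficient}, and respond with $\omega$. At the end, output the cheapest recorded partition.

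With high probability every call to Lemma \ref{lem:route} succeeds. By Lemma \ref{lem:search}, some round has $\ip{a,x^{\cS}-x}<1$. That round did not find a violated constraint. So it produced a decomposition with $\ip{\omega,x^{\cS}}\le c_0\eta pn^2+1$. Constraint \eqref{eq:c2} with $X=Y=V$ gives $\cut(\cS)\le31pn^2$. By Lemma \ref{lem:sufficient}, the partition recorded in that round cuts at most $\cut(\cS)+O(k^2\eta pn^2)\le\cut(\cS)+\e pn^2$ edges.
\end{proof}

\section{Exact Recovery at the Sparsity Threshold}\label{sec:exact}

Fix $\gamma\in(0,1]$, and put
\[ D=(1+\gamma/4)\,\frac{pn}2,\qquad\delta=\frac{\gamma}{128}\,16^{-4/\gamma}. \]
Let $N(u)$ be the neighbourhood of $u$ in $G$. Given $Z\subseteq V$ with indicator vector $\mathbf 1_Z$, let $z\in[0,1]^V$ minimize $\|z-\mathbf 1_Z\|_1$ subject to the vertex budgets
\begin{equation}\label{eq:budget}
\sum_{v\in N(u)}(z_u-z_v)_+\le Dz_u,\qquad\sum_{v\in N(u)}(z_v-z_u)_+\le D(1-z_u)\qquad\text{for all }u\in V.
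\end{equation}
This is a linear program. Define $Z^+=\{u:z_u>1/2\}$.

\begin{lemma}\label{lem:halve}
Suppose that $\sigma(S),\sigma(S')\ge(1+\gamma)p$, and that every vertex has at most $D$ neighbours on the other side. If $|Z\triangle S|\le\delta n$, then $|Z^+\triangle S|\le|Z\triangle S|/2$.
\end{lemma}

\begin{proof}
Let $m=|Z\triangle S|$ and $y_u=|z_u-\mathbf 1_S(u)|$. The vector $\mathbf 1_S$ satisfies \eqref{eq:budget}, so $\|y\|_1\le2m$. We may assume $m>0$. Let $P$ be either side. The first budget, if $P=S'$, or the second, if $P=S$, gives
\begin{equation}\label{eq:y}
\sum_{v\in N(u)\cap P}(y_u-y_v)_+\le Dy_u\qquad\text{for all }u\in P.
\end{equation}
Define
\[ X_t=\{u\in P:y_u>t\},\qquad F(\theta)=\int_\theta^1|X_t|\,dt=\sum_{u\in P}(y_u-\theta)_+,\qquad\theta_0=\frac{32m}{\gamma n}. \]
The choice of $\delta$ gives $(4\theta_0)^{\gamma/4}\le1/16$, and in particular $\theta_0\le1/4$. For $t\ge\theta_0$ we have $|X_t|\le2m/\theta_0=\gamma n/16$. Therefore
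\[ e(X_t,P\setminus X_t)\ge(1+\gamma)(1-\gamma/8)\frac{pn}2|X_t|\ge(1+\gamma/4)D|X_t| . \]
Integrate this from $\theta\ge\theta_0$ to $1$. An edge $uv$ inside $P$ with $y_u>y_v$ is counted on the left only if $u\in X_\theta$, and then on an interval of length at most $y_u-y_v$. By \eqref{eq:y},
\[ (1+\gamma/4)D\,F(\theta)\le D\sum_{u\in X_\theta}y_u=D\big(F(\theta)+\theta|X_\theta|\big). \]
The function $F$ is continuous and piecewise linear, with derivative $-|X_\theta|$. So the inequality says that $\theta^{\gamma/4}F(\theta)$ is non-increasing on $[\theta_0,1]$. Hence
\[ |\{u\in P:y_u\ge1/2\}|\le4F(1/4)\le4(4\theta_0)^{\gamma/4}F(\theta_0)\le\frac14\sum_{u\in P}y_u . \]
Every vertex of $Z^+\triangle S$ has $y_u\ge1/2$. Adding the bounds for the two sides gives $|Z^+\triangle S|\le m/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
(a) Put $\e=\gamma\delta/12$. For large $C$, Chernoff bounds show that with high probability $R$ has maximum degree at most $D$. For fixed $X\subseteq S$ and $Y\subseteq S'$, the probability that $R$ has more than $p|X||Y|+\e pn^2$ edges between them is at most $\exp(-\e^2pn^2/2)$. With high probability, none of these $2^n$ events occurs.

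By Theorem \ref{thm:main} with accuracy $\e/2$, we find a bisection $(Z,V\setminus Z)$ that costs at most $\e pn^2$ more than $(S,S')$. Let $X=S\setminus Z$ and $Y=Z\setminus S$. These sets have the same size $t$. After renaming $S$ and $S'$ if necessary, $t\le n/4$. The difference between the two costs is
\begin{align*}
&e(X,S\setminus X)+e(Y,S'\setminus Y)-e(X,S'\setminus Y)-e(S\setminus X,Y)\\
&\qquad\ge2\gamma p\,t(n/2-t)-2\e pn^2\ge\gamma ptn/2-2\e pn^2 .
\end{align*}
Thus $|Z\triangle S|=2t\le12\e n/\gamma=\delta n$. Now replace $Z$ by $Z^+$ a total of $\lceil\log_2n\rceil$ times. By Lemma \ref{lem:halve}, the result is $S$.

(b) The adversary chooses $S$ uniformly, deletes nothing, and adds each pair inside a side independently with probability $p$. Given $S$, the graph has law $G(n,p)$, so it is independent of $S$. A set of $t\le n/4$ vertices inside a side has fewer than $(1-\gamma)pt(n/2-t)$ edges to the rest of that side with probability at most $\exp(-\gamma^2ptn/8)$. This is at most $n^{-3t}$ when $C\ge24/\gamma^2$. A union bound finishes the proof.
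\end{proof}

\section{Constant-factor Approximation at Lower Density}\label{sec:balanced}

We use the structure theorem of Arora, Rao and Vazirani, applied to the unit vectors $\sqrt2f_u$.

\begin{fact}[{\cite[Theorem 1]{ARV09}}]\label{fact:arv}
There is an absolute constant $c\in(0,1)$ with the following property. Given $x\in\cK'$, a randomized polynomial time algorithm finds with high probability sets $X,Y$ of size at least $cn$ such that $x_{uv}\ge c/\sqrt{\log n}$ for all $u\in X$ and $v\in Y$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
By Lemma \ref{lem:diffuse}, we may assume that the planted bisection $\cS$ is $(p,30)$-diffuse. Note that $x^{\cS}\in\cK'$. Put $\tau=c/\sqrt{\log n}$, and run Lemma \ref{lem:search} on $\cK'$. For each proposal, check \eqref{eq:short} with $W=V$ and $\beta=\ell=1$. If it fails, respond with the violated constraint from Lemma \ref{lem:short}. This cannot happen in every round. So with high probability we reach a point $x\in\cK'$ with
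\[ \sum_{e\in E}\min\{1,x_e/\tau\}=O(pn^2+n\sqrt{\log n}). \]
Take $X,Y$ from Fact \ref{fact:arv}. For $t\in[0,\tau)$, the set of vertices within distance $t$ of $X$ contains $X$ and avoids $Y$. For uniformly random $t$, it cuts an edge $e$ with probability at most $\min\{1,x_e/\tau\}$. We output the cheapest of these sets.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:diffuse}}\label{app:diffuse}

All edges cut by $\cS$ lie in $R$, so it suffices to count edges of $R$. A binomial variable with mean at most $\mu$ exceeds $t\ge\mu$ with probability at most $(e\mu/t)^t$. Note that $e/30<1/11$.

Fix $j\ge1$ and a set $U$ of size $s$. Put $z=n/s$ and $a=2^{-j}\sqrt z$. The number of edges of $R$ inside $U$ is binomial with mean $\mu=p\,x^{\cS}(K(U))$. The right side of \eqref{eq:c1} is $t=30js+30(1+a)\mu$. So the constraint fails with probability at most
\[ \big(11(1+a)\big)^{-30js}\le(11^ja)^{-30s}\le5^{-30js}z^{-15s}. \]
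There are at most $(ez)^s$ sets of size $s$. Summing over these sets and over $j$ gives at most $(2z)^{-14s}$. This is at most $n^{-14}$, because $(2n/s)^s\ge n$ for $1\le s\le n$. Summing over $s$ gives $n^{-13}$.

For fixed $X$ and $Y$, the number of edges of $R$ between them is binomial with mean at most $p|X||Y|$. So \eqref{eq:c2} fails with probability at most $11^{-30n}$. There are at most $4^n$ pairs of sets, and $4^n11^{-30n}\le n^{-13}$. \qed

\section{Why an additive error is needed}\label{app:hard}

For $p=1$ the model contains all graphs, as noted in \cite{MMV12}. Padding extends this observation to all densities.

\begin{proposition}
Fix $\rho\ge1$ and a polynomial time computable function $p=p(n)\in[1/n,1]$. Suppose that a randomized polynomial time algorithm finds a bisection of cost at most $\rho\cut(\cS)$ with probability at least $2/3$, against every adversary in $\SR(n,p)$. Then Minimum Bisection has a randomized $\rho$-approximation algorithm on all graphs. By \cite{B26}, this implies $\mathrm{NP}\subseteq\mathrm{BPP}$.
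\end{proposition}

\begin{proof}
Let $H$ have $N$ vertices, where $N$ is even and large. Replace each vertex by a clique of size $N^3$. Replace the edges of $H$ by vertex-disjoint edges between the corresponding cliques. The resulting graph $H'$ has $n=N^4$ vertices. Splitting a clique costs at least $N^3-1>\rho N^2$. So a $\rho$-approximate bisection of $H'$ gives one of $H$. Fix an optimal bisection of $H'$. Its crossing edges form a matching of size at most $\sqrt n$.

If $R$ has no matching of size $\sqrt n$, then deleting some $\sqrt n$ vertices from each side removes all its edges. This has probability at most $n^{2\sqrt n}\exp(-p(n/2-\sqrt n)^2)=o(1)$.

The adversary chooses $S$ uniformly. It then picks a uniformly random bijection $V(H')\to[n]$ among those that send the fixed bisection to $(S,S')$ and its crossing edges into $R$, and outputs the image of $H'$. Such a bijection exists with probability $1-o(1)$. Conditioned on this event, the experiment is invariant under permutations of $[n]$, so the bijection is uniform among all bijections. Hence the algorithm succeeds with probability at least $2/3-o(1)$ on a uniformly relabelled copy of $H'$, which we can generate without knowing the optimal bisection.
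\end{proof}

\end{document}
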